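\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rd}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}

\title[Dynamic scaling at the Curie point]{Dynamic scaling for the stochastic Landau--Lifshitz--Baryakhtar equation at the Curie point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Landau--Lifshitz--Baryakhtar equation on $\Z^d$, $d\le3$, with exchange damping and thermal noise, also known as Model~J. Halperin and Hohenberg predicted that its dynamic exponent at the Curie point is $z=(d+2-\eta)/2$. With $z$ defined through the mean width of the spectral line, we prove this identity for $d=1,2$, where a power-law exchange produces the transition, and we prove $z\le(d+2-\eta)/2$ for $d=3$. For the nearest-neighbour ferromagnet on $\Z^3$ this gives $z\le5/2$, whereas $z\ge3$ without precession. For $d=1$ we find the relaxation time up to constants, uniformly across the transition. No parameter is assumed to be small, and the undamped dynamics is included.
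\end{abstract}

\keywords{Stochastic Landau--Lifshitz--Baryakhtar equation, Model J, dynamic critical exponent, Ward identities, anomalous spin diffusion}
\subjclass[2020]{Primary: 82C27; Secondary: 60H15, 60K35, 82D40}

\maketitle
\tableofcontents

\section{Introduction}

In Baryakhtar's theory of magnetic relaxation \cite{Bar}, the magnetization $u$ of a ferromagnet obeys the Landau--Lifshitz--Baryakhtar (LLBar) equation
\[
\partial_tu=\lambda_rH-\lambda_e\Delta H-\gamma\,u\times H,
\qquad H=\alpha\Delta u+\kappa_1u-\kappa_2|u|^2u .
\]
The length of $u$ is unconstrained, so the equation can be used near the Curie point, with $\kappa_1$ driving the transition. At such temperatures noise cannot be neglected. Butori, Evangelopoulos-Ntemiris, Marino and Orteu-Capdevila \cite{BEMO} recently proved global well-posedness of the stochastic equation for $d\le3$, with spatially regular noise and rough initial data. Here we ask how fast the magnetization relaxes at the transition itself.

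For this question the noise must satisfy the fluctuation--dissipation relation, so that the equilibrium state is the Gibbs measure. We keep the atomic lattice as the short-distance cutoff. We also work in the exchange approximation $\lambda_r=0$, in which the magnetization is conserved. The equation for $u_x(t)\in\R^3$, $x\in\Z^d$, is then
\begin{equation}\label{eq:main}\tag{sLLBar}
\begin{cases}
\rd u=\bigl(-\lambda_e\Delta H-\gamma\,u\times H\bigr)\,\rd t+\sqrt{2\lambda_eT}\;\nabla\!\cdot\rd W,\\[1mm]
H_x=\sum_yJ(x-y)(u_y-u_x)+\kappa_1u_x-\kappa_2|u_x|^2u_x .
\end{cases}
\end{equation}
Here $\Delta$ and $\nabla\cdot$ are the lattice Laplacian and divergence, and $W$ consists of independent $\R^3$-valued Brownian motions indexed by the edges. The parameters satisfy $\gamma,T,\kappa_2>0$, $\lambda_e\ge0$ and $\kappa_1\in\R$. A nearest-neighbour kernel $J$ gives the exchange field $\alpha\Delta u$. This kernel produces no spontaneous magnetization for $d\le2$, so we also allow power-law kernels.

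Equation \eqref{eq:main} is Model~J in the classification of Hohenberg and Halperin \cite{HH77}. At the Curie point, correlations are expected to decay like $|x|^{2-d-\eta}$, and fluctuations of wavelength $\ell$ to relax in time $\ell^z$. Van Hove's theory \cite{VH} assumes that the spin conductivity stays finite, which leads to $z=4-\eta$. Kawasaki \cite{Ka} and Halperin and Hohenberg \cite{HH69} argued that the precession makes the conductivity diverge. Their prediction is
\begin{equation}\label{eq:HH}
z=\frac{d+2-\eta}{2},
\end{equation}
which is close to $5/2$ in three dimensions.

We define $z$ through the mean width of the spectral line, and prove the following.
\begin{itemize}
\item For $d=1,2$, the identity \eqref{eq:HH} holds. For $d=1$ we also obtain matching upper and lower bounds on the autocorrelation function.
\item For $d=3$, the inequality $z\le(5-\eta)/2$ holds. For the nearest-neighbour ferromagnet this implies $z\le5/2$ and the failure of van Hove's theory.
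\end{itemize}
The matching lower bound for $d=3$ remains open. There we obtain only $z\ge(4-\eta)/2$.

\subsection{Overview of previous results in the literature}

Work on the stochastic LLBar equation has concentrated on well-posedness and on the existence of invariant measures, see \cite{GST,BEMO,LX} and the references there. These results do not address the phase transition.

The law \eqref{eq:HH} is supported by the renormalization group calculation of Ma and Mazenko \cite{MM}, by mode-coupling theory and by neutron scattering; see the review \cite{FS}. Lower bounds on $z$ are classical. They follow from Dirichlet forms for reversible dynamics \cite{Ha}, and from the second moment of the spectral line for spin dynamics \cite{dG}. Our lower bounds on $z$ are of these two kinds.

Upper bounds on relaxation times at a critical point are harder to obtain. Polynomial bounds with non-optimal exponents are known for the Glauber dynamics of the Ising model in two dimensions \cite{LS} and in high dimensions \cite{BD}. For non-reversible systems with a product invariant measure, the resolvent method \cite{LQSY} proves power-law superdiffusivity, again with non-optimal exponents. Sharp exponents are known for special one-dimensional models such as the stochastic Burgers equation \cite{BQS}. We know of no earlier rigorous upper bound on $z$ for Model~J or for the Heisenberg ferromagnet at its Curie point.

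Our proof tests the spin current against a quadratic function of the slow variables. This idea comes from mode-coupling theory, and it is used in \cite{LQSY} and by Prosen \cite{Pr} and Doyon \cite{Do}. In those works a separate bound on the lifetime of the quadratic function is needed. We instead estimate this lifetime by the unknown line width itself, which loses nothing in the exponent.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} defines equilibrium solutions and the exponents. Section~\ref{sec:results} states the results. Section~\ref{sec:proofs} contains the proofs, whose central step is Proposition~\ref{prop:key}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Scales $\ell$ are positive integers, and $B_\ell=\{x\in\Z^d:|x|_\infty\le\ell\}$. We write $\|\cdot\|$ for the norm of $L^2(\mathbb P)$ and $|\cdot|_2$ for the norm of square-summable sequences. If $F$ is a function of the spin configuration, then $F_t=F(u(t))$. For finitely supported $f\colon\Z^d\to\R$, put
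\[
X(f)=\sum_xf_xu_x\in\R^3,\qquad \sigma(f)=\|X(f)\| .
\]
The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, may depend on $d,J,T,\gamma,\lambda_e,\kappa_2$, on a bound for $|\kappa_1|$, and on the test function $\varphi$ introduced below. Any further dependence is indicated.

\subsection{Equilibrium solutions}

The following assumption is in force throughout.

\begin{assumption}[Exchange kernel]
For some $\alpha>0$, one of the following holds.
\begin{enumerate}
\item[(NN)] $d=3$ and $J(x)=\alpha\mathbf 1_{\{|x|_1=1\}}$. In this case we set $s=2$.
\item[(LR)] $d\in\{1,2,3\}$, $0<s<\min\{d,2\}$ and $J(x)=\alpha|x|_1^{-d-s}\mathbf 1_{\{x\ne0\}}$.
\end{enumerate}
\end{assumption}

Consider first \eqref{eq:main} on the torus $(\Z/L\Z)^d$, with $L$ even and $J$ periodized. Then $H=-\nabla\cE$, where
\[
\cE(u)=\frac14\sum_{x,y}J(x-y)|u_x-u_y|^2+\sum_x\Bigl(\frac{\kappa_2}4|u_x|^4-\frac{\kappa_1}2|u_x|^2\Bigr).
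\]
The energy $\cE$ is a Lyapunov function, so solutions are global. Damping and noise together are reversible for the Gibbs measure $\mu_L\propto e^{-\cE/T}\rd u$. The vector field $u\times H$ is divergence free and preserves $\cE$. Hence there is a stationary solution $(u(t))_{t\in\R}$ with marginal $\mu_L$, and its time reversal solves the equation with $-\gamma$ in place of $\gamma$.

Integration by parts gives $\E[|u_0|^pu_0\cdot H_0]=-(p+3)T\,\E|u_0|^p$ for $p\ge0$. The exchange term contributes a nonpositive amount to the left side, by H\"older's inequality and translation invariance. Therefore
\[
\kappa_2\E|u_0|^{p+4}\le\kappa_1\E|u_0|^{p+2}+(p+3)T\,\E|u_0|^p ,
\]
and all moments of $u_0$ are bounded uniformly in $L$. By Kolmogorov's criterion, the periodically extended stationary solutions are tight in $C(\R;\R^3)^{\Z^d}$.

An \emph{equilibrium solution} is any limit in law of these solutions along $L_n\to\infty$, with parameters $\kappa_1^{(n)}\to\kappa_1$. It is a weak solution of \eqref{eq:main}, stationary in space and time. We set
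\[
G(x)=\E[u_0\cdot u_x],\quad
\chi_\ell=\sum_{x\in B_\ell}G(x),\quad
\chi=\lim_{\ell\to\infty}\chi_\ell,\quad
m=\lim_{\ell\to\infty}\frac{\sigma(\mathbf 1_{B_\ell})}{|B_\ell|}.
\]
The limits exist by Section~\ref{sec:static}. They are the susceptibility and the spontaneous magnetization. We call the solution \emph{critical} if $m=0$ and $\chi=\infty$. All results hold for every solution of the stated type, so no uniqueness of the Gibbs state is needed.

\begin{lemma}[Existence of critical solutions]\label{lem:exist}
There is a bounded interval such that, for every $N\in(3T,\infty]$, some equilibrium solution with $\kappa_1$ in this interval has $m=0$ and $N/2\le\chi\le N$. In particular, critical solutions exist.
\end{lemma}

The proof is given in Section~\ref{sec:static}.

\subsection{Scaling and criticality}

Fix a nonzero real function $\varphi\in C_c^\infty((-1,1)^d)$ and let $f_\ell=\varphi(\cdot/\ell)$. The total spin of a block of side $\ell$ has size
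\[
\Sigma_\ell=(\ell^d\chi_\ell)^{1/2}.
\]
The \emph{autocorrelation} and the \emph{line width} at scale $\ell$ are
\begin{equation}\label{eq:Gamma}
\cC_\ell(t)=\frac{\E[X_0(f_\ell)\cdot X_t(f_\ell)]}{\sigma(f_\ell)^2},
\qquad
\Gamma_\ell=\int_1^\infty\frac{1-\cC_\ell(t)}{t^2}\,\rd t .
\end{equation}
To explain the name, write $\cC_\ell(t)=\int\cos(\omega t)\,S_\ell(\rd\omega)$. The probability measure $S_\ell$ is the normalized dynamic structure factor. We have
\begin{equation}\label{eq:psi}
\int_1^\infty\frac{1-\cos\omega t}{t^2}\,\rd t\asymp\min\{|\omega|,1\},
\end{equation}
because the left side is continuous, positive for $\omega\neq0$, asymptotic to $\pi|\omega|/2$ at $0$, and tends to $1$ at infinity. Thus $\Gamma_\ell$ is comparable to the mean of $|\omega|$ under $S_\ell$, truncated at the microscopic frequency $1$. For example, $\cC_\ell(t)=e^{-|t|/\tau}$ gives $\Gamma_\ell=\tau^{-1+o(1)}$. The exponents are defined by
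\begin{equation}\label{eq:exponents}
2-\eta=\liminf_{\ell\to\infty}\frac{\log\chi_\ell}{\log\ell},
\qquad
z=\liminf_{\ell\to\infty}\frac{\log(1/\Gamma_\ell)}{\log\ell}.
\end{equation}

The heuristic behind \eqref{eq:HH} is short. By equipartition, a block spin of size $\Sigma_\ell$ feels a field of order $T/\Sigma_\ell$ from its neighbours. It should therefore precess with frequency $\gamma T/\Sigma_\ell$, and this is \eqref{eq:HH}. Damping alone gives the rate $\lambda_eT\ell^{d-2}/\Sigma_\ell^2$, which is van Hove's law.

Pure power laws for $\chi_\ell$ are not known in general. In the spirit of \cite{ADC}, we call a scale $\ell$ \emph{$K$-regular}, for an integer $K>4$, if
\[
\chi_{K\ell}\ge2\chi_{4\ell}.
\]
If $\chi_\ell\asymp\ell^b$ with $b>0$, then for some $K$ every scale is $K$-regular.

\section{Main results}\label{sec:results}

\subsection{The Curie point}

Put $w_\ell=1$ if $d=1$, $w_\ell=\log\ell$ if $d=2$, and $w_\ell=\ell$ if $d=3$.

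\begin{theorem}[Critical line width]\label{thm:main}
Let $u$ be a critical solution and let $\varphi\ge0$.
\begin{enumerate}[(1)]
\item For every $K$ and all sufficiently large $K$-regular $\ell$,
\[
\Gamma_\ell\gtrsim_K\Sigma_\ell^{-1}\gtrsim\ell^{-(d+s)/2}.
\]
\item For all sufficiently large $\ell$, we have $\Gamma_\ell\lesssim\sqrt{w_\ell}\;\Sigma_\ell^{-1}$.
\item There is $K$ such that the integers $n$ for which $2^n$ is $K$-regular have positive lower density. If $s<1$, then $\Sigma_\ell\asymp\ell^{(d+s)/2}$, and for some $K$ every scale is $K$-regular.
\end{enumerate}
\end{theorem}

\begin{corollary}[The Halperin--Hohenberg law]\label{cor:HH}
In the setting of Theorem~\ref{thm:main}, we have $\min\{s,1\}\le2-\eta\le s$, and
\[
z=\frac{d+2-\eta}2\quad\text{if }d\le2,
\qquad\qquad
\frac{4-\eta}2\le z\le\frac{5-\eta}2\quad\text{if }d=3 .
\]
In particular, $z=(d+s)/2$ if $d\le2$ and $s\le1$.
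\end{corollary}

For $d\le2$ this includes the range $s>d/2$, where the critical point is expected to be non-Gaussian. The proofs are in Section~\ref{sec:proof-critical}.

\subsection{The nearest-neighbour ferromagnet}

The spin conductivity at length $\ell$ and time $t$ is defined by the Einstein formula
\[
\Lambda(\ell,t)=\frac{\|X_t(f_\ell)-X_0(f_\ell)\|^2}{6Tt\,|\nabla f_\ell|_2^2}.
\]
The next theorem compares \eqref{eq:main} with the equation for $\gamma=0$, which has the same Gibbs measures.

\begin{theorem}[Failure of van Hove's theory]\label{thm:NN}
Assume \textup{(NN)}. Let $u$ be a critical solution and let $\varphi\ge0$.
\begin{enumerate}[(1)]
\item If $\gamma=0$, then $\Lambda(\ell,t)\le\lambda_e$ for all $\ell$ and $t$, and $z\ge4-\eta\ge3$.
\item If $\gamma>0$, then $z\le5/2$. Moreover, for every $K$ and every sufficiently large $K$-regular $\ell$, there is a time $t\in[c_K\ell,C_K\ell^{5/2}]$ with
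\[
\Lambda(\ell,t)\gtrsim_K\frac{\Sigma_\ell}{\ell\log\ell}\gtrsim\frac{\ell}{\log\ell}.
\]
\end{enumerate}
\end{theorem}

The quantity $\Sigma_\ell/\ell$ has exponent $(3-\eta)/2$, which is the predicted exponent of the conductivity \cite{HH77}.

\begin{remark}
For $d\ge2$, our bounds do not imply that $\cC_\ell$ drops by a fixed amount before time $\Sigma_\ell$, since the mean of $|\omega|$ could be carried by a small part of $S_\ell$. This is not expected to happen, because the predicted line shape decays faster than a Lorentzian \cite{FS}. For $d=1$ it is excluded by Theorem~\ref{thm:sharp}.
\end{remark}

A time-averaged response function does relax completely on the time scale $\Sigma_\ell$, for every kernel that we consider. Define the torque
\[
P(f)=-\sum_xf_x\,u_x\times H_x .
\]
Rotating each initial spin about the axis $e_i$ by the angle $\varepsilon f_x$ multiplies the Gibbs density by $1+\varepsilon P^i(f)/T+O(\varepsilon^2)$. The function $\mathcal R$ below therefore measures how much of an imposed twist between two blocks is left at time $t$.

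\begin{proposition}[Relaxation of a twist]\label{prop:twist}
In the setting of Theorem~\ref{thm:main}(1), there is $y$ with $2\ell<|y|_\infty\le(K+2)\ell$ such that the following holds. Let $F=X(f_\ell(\cdot-y))\times X(f_\ell)$ and $\mathcal R(t)=\E[F_t\cdot P_0(f_\ell)]$. Then $\mathcal R(0)>0$ and
\[
\Bigl|\frac1t\int_0^t\frac{\mathcal R(r)}{\mathcal R(0)}\,\rd r\Bigr|\lesssim_K\frac{\Sigma_\ell}t+\ell^{-1/2},\qquad t>0 .
\]
\end{proposition}

Theorem~\ref{thm:NN} and Proposition~\ref{prop:twist} are proved in Section~\ref{sec:proof-NN}.

\subsection{Sharp bounds on the autocorrelation}

Define the correlation length $\xi=\chi^{1/s}\in(0,\infty]$ and the frequency
\[
\omega_\ell=m\ell^{-s}+\ell^{-(d+s)/2}.
\]

\begin{theorem}[Dynamic scaling up to constants]\label{thm:sharp}
Let $u$ be an equilibrium solution. If $m>0$, assume that $\varphi$ is odd.
\begin{enumerate}[(1)]
\item Let $d=1$. Then, for $C\le\ell\le c\xi$,
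\begin{equation}\label{eq:sharp}
1-\cC_\ell(t)\asymp(\omega_\ell t)^2\quad\text{for }1\le t\le c/\omega_\ell,
\qquad\text{and}\qquad\Gamma_\ell\asymp\omega_\ell .
\end{equation}
The constants are uniform over equilibrium solutions with bounded $\kappa_1$.
\item Let $d\le3$ and $m>0$. Then \eqref{eq:sharp} holds for all large $\ell$, with constants depending also on $m$.
\end{enumerate}
\end{theorem}

For $d=1$ and $z=(1+s)/2$, this describes both sides of the transition. On the paramagnetic side, fluctuations at scale $c\xi$ evolve on the time scale $\xi^z$. On the ferromagnetic side, the critical frequency $\ell^{-z}$ crosses over to the spin-wave frequency $m\ell^{-s}$ at $\ell\asymp m^{-2/(1-s)}$.

\begin{corollary}[Scaling limits]\label{cor:limit}
Let $d=1$, let $u$ be critical, and put $z=(1+s)/2$. Then the processes $Z^\ell_t=\ell^{-z}X_{\ell^zt}(f_\ell)$ are tight in $C([0,\infty);\R^3)$. Every limit $Z$ has paths in $H^1_{\rm loc}$ and satisfies $\E|Z_t-Z_0|^2\asymp t^2$ for $0\le t\le c$.
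\end{corollary}

The proofs are in Section~\ref{sec:proof-sharp}.

\begin{remark}[Unit spins]
For $\lambda_e=0$, the proofs also apply to the classical Heisenberg model, with $|u_x|=1$ and the Hamiltonian Landau--Lifshitz dynamics. The identity \eqref{eq:ward} holds on spheres. The inequalities \eqref{eq:IR} and \eqref{eq:dunlop} follow by letting $\kappa_1=\kappa_2\to\infty$ on a fixed torus. The Curie point is then reached by tuning $T$.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Overview and auxiliary results}

Let $X$ and $Y$ be the normalized spins of two disjoint blocks of side $\ell$. Rotation invariance gives an exact formula for the mean rate at which $X$ sweeps out area around $Y$. This rate is of order $1/\Sigma_\ell$ when $X$ and $Y$ are correlated. On the other hand, area is controlled by $H^{1/2}$ norms in time, and these are stable under Lipschitz maps. The squared $H^{1/2}$ norms of $X$ and $Y$ both equal $2\Gamma_\ell$. Together these facts give $\Gamma_\ell\gtrsim1/\Sigma_\ell$.

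We begin with the exact identities. For finitely supported $f$ and $i=1,2,3$, let
\begin{gather*}
R_f^i=\sum_xf_x\,(e_i\times u_x)\cdot\partial_{u_x},\qquad
D(f)=-\lambda_e\sum_x(\Delta f)_xH_x,\\
I(f)=\sum_{x,y}J(x-y)G(x-y)(f_x-f_y)^2+|\nabla f|_2^2 .
\end{gather*}
Equation \eqref{eq:main} gives
\begin{equation}\label{eq:ito}
X_t(f)-X_0(f)=\int_0^t\bigl(\gamma P_r(f)+D_r(f)\bigr)\,\rd r+N_t ,
\end{equation}
where $N$ is a Brownian motion with $\|N_t\|^2=6\lambda_eTt\,|\nabla f|_2^2$.

\begin{lemma}[Basic identities]\label{lem:basic}
Let $F$ be a smooth real function of finitely many spins, such that $F$ and $\nabla F$ grow at most polynomially. Then
\begin{equation}\label{eq:ward}
\E[F\,P^i(f)]=T\,\E[R_f^iF].
\end{equation}
For $t\ge0$, omitting the argument $f$,
\begin{equation}\label{eq:fb}
\begin{aligned}
\E[F_0(X_t-X_0)]&=\int_0^t\E[F_0(\gamma P_r+D_r)]\,\rd r,\\
\E[F_t(X_t-X_0)]&=\int_0^t\E[F_t(\gamma P_r-D_r)]\,\rd r .
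\end{aligned}
\end{equation}
Moreover, $\|D(f)\|\lesssim|\Delta f|_2$, $\sigma(f)\gtrsim|f|_2$, and
\begin{equation}\label{eq:second}
\|P(f)\|^2+\|D(f)\|^2\lesssim I(f),\qquad
\sup_{|r|\le t}\|X_r(f)-X_0(f)\|^2\lesssim t^2I(f)\quad(t\ge1).
\end{equation}
\end{lemma}

\begin{proof}
We argue on a torus. Each statement passes to the limit, because all moments are uniformly bounded and $J$ is summable.

The vector field $R^i_f$ is divergence free and $R_f^i\cE=P^i(f)$. Integration by parts gives \eqref{eq:ward}. The first line of \eqref{eq:fb} follows from \eqref{eq:ito}. The second is the same identity for the reversed process $r\mapsto u(t-r)$, whose drift is $-\gamma P+D$.

Local rotations change only the part $-\frac12\sum_{x,y}J(x-y)\,u_x\cdot u_y$ of $\cE$. Furthermore,
\[
\sum_i(R_f^i)^2(u_x\cdot u_y)=-2(f_x-f_y)^2\,u_x\cdot u_y .
\]
Taking $F=P^i(f)$ in \eqref{eq:ward} and summing over $i$, we find
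\[
\|P(f)\|^2=T\sum_{x,y}J(x-y)G(x-y)(f_x-f_y)^2 .
\]
Integration by parts along constant vector fields gives
\[
\Bigl\|\sum_xg_xH_x\Bigr\|^2=T\sum_i\E\,\nabla^2\cE[ge_i,ge_i]\lesssim|g|_2^2,
\qquad
\E\Bigl[X(g)\cdot\sum_xg_xH_x\Bigr]=-3T|g|_2^2 .
\]
The choice $g=\Delta f$ bounds $D(f)$. The choice $g=f$ and the Cauchy--Schwarz inequality bound $\sigma(f)$ from below. Since $|\Delta f|_2\lesssim|\nabla f|_2$, the estimates \eqref{eq:second} follow, the second one by \eqref{eq:ito}.
\end{proof}

The next lemma is a stationary version of the classical fact that the area enclosed by a curve is bounded by its squared $H^{1/2}$ norm. For a square-integrable $\R^3$-valued function $U$ of the configuration, put
\[
[U]^2=\int_1^\infty\|U_t-U_0\|^2\,\frac{\rd t}{t^2}.
\]

\begin{lemma}[Area inequality]\label{lem:area}
There is a universal constant $C$ such that
\[
\bigl|\E[(U_0+U_1)\cdot(V_1-V_0)]\bigr|\le C\,[U]\,[V].
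\]
\end{lemma}

\begin{proof}
Time shifts form a strongly continuous unitary group $e^{itA}$ on the complex $L^2$ space of the process. By stationarity, the expectation equals
\[
\E[U_0\cdot V_1-U_1\cdot V_0]=\langle U,2i\sin(A)V\rangle .
\]
Its modulus is at most $2\,\||\sin A|^{1/2}U\|\,\||\sin A|^{1/2}V\|$. Now $\|U_t-U_0\|^2=2\langle U,(1-\cos tA)U\rangle$ and $|\sin\omega|\le\min\{|\omega|,1\}$. Hence \eqref{eq:psi} and the spectral theorem give $\||\sin A|^{1/2}U\|\le C[U]$. The same holds for $V$.
\end{proof}

\subsection{Static estimates}\label{sec:static}

The methods of this subsection are known, and we include the arguments in the form that we need. A superscript $L$ refers to $\mu_L$, and $\chi^L$ is the sum of $G^L$ over the torus. Expanding the exponential of the pair interaction shows that every monomial in the components $u_x^i$ has nonnegative expectation. In particular $G\ge0$.

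Our kernels are reflection positive, so the infrared bound holds \cite{FSS,FILS,Bi}. It states that, for every nonzero dual momentum $k\in(-\pi,\pi]^d$,
\begin{equation}\label{eq:IR}
0\le\sum_xG^L(x)e^{-ik\cdot x}\le\frac{3T}{\sum_xJ(x)(1-\cos k\cdot x)}\lesssim|k|^{-s}.
\end{equation}
Since $s<d$, every equilibrium solution therefore satisfies
\[
G(x)=m^2+\int_{[-\pi,\pi]^d}e^{ik\cdot x}\,\widehat G(k)\,\frac{\rd k}{(2\pi)^d},\qquad0\le\widehat G(k)\lesssim|k|^{-s},
\]
where $m^2=\lim_nL_n^{-d}\chi^{L_n}$. Splitting the integral at $|k|=1/\ell$ gives
\begin{equation}\label{eq:IR2}
0\le\sigma(f)^2-m^2\Bigl(\sum_xf_x\Bigr)^2\lesssim\ell^{d+s}\qquad\text{if }|f|\le\mathbf 1_{B_\ell}.
\end{equation}

The first inequality below is due to Dunlop \cite{Du} and to Kunz, Pfister and Vuillermot \cite{KPV}. The last assertion is the argument of Aizenman and Simon \cite{AS}.

\begin{lemma}[Correlation inequalities]\label{lem:corr}
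The following hold on tori and for equilibrium solutions. For sites $x_1,\dots,x_4$, write $G_{ij}=G(x_i-x_j)$. Then
\begin{gather}
0\le\E[u^1_{x_1}u^1_{x_2}u^2_{x_3}u^2_{x_4}]\le\tfrac19G_{12}G_{34},\label{eq:dunlop}\\
\E[(u_{x_1}\cdot u_{x_2})(u_{x_3}\cdot u_{x_4})]\le G_{12}G_{34}+\tfrac13(G_{13}G_{24}+G_{14}G_{23}).\label{eq:leb}
\end{gather}
In particular,
\begin{equation}\label{eq:fourth}
\E|X(g)|^4\le\tfrac53\sigma(g)^4\qquad\text{if }g\ge0 .
\end{equation}
Finally, let $q_r=\frac1{3T}\sum_{x\in B_r}\sum_{y\notin B_r}G(x)J(x-y)$. If $q_r\le\frac12$, then $\chi\le2\chi_r$.
\end{lemma}

\begin{proof}
Work on a torus, and let $a_x=|u^1_x|$ and $b_x=|(u_x^2,u_x^3)|$. Given $(a,b)$, the signs of $u^1$ form an Ising model with couplings $J(x-y)a_xa_y/T$. The directions of $(u^2,u^3)$ form an independent plane rotator model with couplings $J(x-y)b_xb_y/T$. By Ginibre's inequalities \cite{Gi}, the two-point functions of both models are nonnegative and increase with the couplings. Hence the logarithms of their partition functions have nonnegative mixed second derivatives in $a$ and in $b$, respectively.

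The variables $a$ and $b$ interact only through the factors $\exp(-\kappa_2a_x^2b_x^2/2T)$. Thus the law of $(a,-b)$ satisfies the FKG lattice condition. The conditional expectation of $u^1_{x_1}u^1_{x_2}$ increases with $a$, and that of $u^2_{x_3}u^2_{x_4}$ increases with $b$. The FKG inequality gives \eqref{eq:dunlop}.

Denote the expectation in \eqref{eq:dunlop} by $Q_{12|34}$. By $O(3)$ invariance, the left side of \eqref{eq:leb} equals $9Q_{12|34}+3Q_{13|24}+3Q_{14|23}$. This proves \eqref{eq:leb} and \eqref{eq:fourth}.

For $x'\notin B_r$, apply \eqref{eq:ward} with $f=\mathbf 1_{B_r}$, $i=3$ and $F=u_0^2u^1_{x'}$. This yields
\[
\frac T3\,G(x')=\sum_{x\in B_r}\sum_{y\notin B_r}J(x-y)\,\E\bigl[u_0^2u^1_{x'}(u_x^2u_y^1-u_x^1u_y^2)\bigr].
\]
By \eqref{eq:dunlop}, it follows that $G\le G\mathbf 1_{B_r}+p*G$, where
\[
p(y)=\frac{\mathbf 1_{\{y\notin B_r\}}}{3T}\sum_{x\in B_r}G(x)J(x-y),\qquad\sum_yp(y)=q_r .
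\]
All these inequalities pass to the limit. If $q_r\le\frac12$, then iteration and the boundedness of $G$ give $G\le\sum_{n\ge0}p^{*n}*(G\mathbf 1_{B_r})$. Summing over the lattice gives $\chi\le2\chi_r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
On a torus, the identity $\E[u_0\cdot\sum_xH_x]=-3T$ reads
\[
3T+\kappa_1\chi^L=\kappa_2\sum_x\E\bigl[|u_x|^2\,u_0\cdot u_x\bigr].
\]
The right side is nonnegative, and by \eqref{eq:leb} it is at most $\frac53\kappa_2G^L(0)\chi^L$. Hence $\chi^L\le3T$ for $\kappa_1=-1$, and always $G^L(0)\ge3\kappa_1/(5\kappa_2)$. By \eqref{eq:IR}, $G^L(0)\le L^{-d}\chi^L+C$, with $C$ independent of $\kappa_1$. So there is $\kappa_+$ such that $\chi^L\ge L^d$ for $\kappa_1=\kappa_+$.

For large $L$, continuity gives $\kappa_1^{(L)}\in[-1,\kappa_+]$ with $\chi^L=\min\{N,\sqrt L\}$. Any subsequential limit has $m=0$, and $\chi\le N$ by Fatou's lemma. If $\chi<\infty$, then $q_r\to0$ by dominated convergence. Fix $r$ with $q_r<\frac12$. Lemma~\ref{lem:corr} gives $\chi^L\le2\chi_r^L$ for large $L$ in the subsequence, and so $N\le2\chi$.
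\end{proof}

\begin{lemma}[Block spins]\label{lem:blocks}
Let $\psi\in C_c^\infty((-1,1)^d)$ be nonzero, and put $g=\psi(\cdot/\ell)$. Every equilibrium solution has the following properties, with constants that may depend on $\psi$.
\begin{enumerate}[(a)]
\item $\chi_{2\ell}\lesssim\chi_\ell$ and $\sigma(g)\lesssim\Sigma_\ell$. If $\psi\ge0$ and $\ell$ is large, then $\sigma(g)\asymp\Sigma_\ell$.
\item With $\zeta_\ell=\ell\big/\sum_{j=1}^\ell j^{-s}$,
\[
m^2\ell^d+\min\{\chi,\zeta_\ell\}\lesssim\chi_\ell\lesssim m^2\ell^d+\ell^s .
\]
\item $I(g)\lesssim m^2\ell^{d-s}+w_\ell$ for $\ell\ge2$.
\end{enumerate}
\end{lemma}

Note that $\zeta_\ell$ is of order $\ell^s$ if $s<1$, of order $\ell/\log\ell$ if $s=1$, and of order $\ell$ if $s>1$.

\begin{proof}
(a) Since $G\ge0$, the inequality $|f|\le f'$ implies $\sigma(f)\le\sigma(f')$. Let $V_\ell=\sigma(\mathbf 1_{B_\ell})^2$. Then $V_\ell\le|B_\ell|\chi_{2\ell}$ and $|B_\ell|\chi_\ell\le V_{2\ell}$. Covering a cube by smaller ones and using the triangle inequality shows that cubes of comparable sides have comparable $V$. Thus
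\[
|B_{2\ell}|\chi_{2\ell}\le V_{4\ell}\lesssim V_{\lfloor\ell/2\rfloor}\lesssim\ell^d\chi_\ell ,
\]
and $V_\ell\asymp\Sigma_\ell^2$. Finally $|g|\lesssim\mathbf 1_{B_\ell}$, and if $\psi\ge0$, then $g\gtrsim1$ on a cube of side comparable to $\ell$.

(b) The upper bound and the bound $\chi_\ell\gtrsim m^2\ell^d$ follow from \eqref{eq:IR2} and $V_\ell\asymp\Sigma_\ell^2$. Suppose that $\chi>2\chi_\ell$. Then $q_r>\frac12$ for all $r\le\ell$, by Lemma~\ref{lem:corr}. For $x\in B_r$ we have $\sum_{y\notin B_r}J(x-y)\lesssim(r+1-|x|_\infty)^{-s}$. Therefore
\[
\frac\ell2\le\sum_{r=1}^\ell q_r\lesssim\chi_\ell\sum_{j=1}^{\ell}j^{-s}.
\]

(c) We have $|\nabla g|_2^2\lesssim\ell^{d-2}\lesssim w_\ell$, which settles the case (NN). In the case (LR), use $\sum_x(g_{x+y}-g_x)^2\lesssim\ell^d\min\{1,|y|^2/\ell^2\}$ and sum over dyadic shells in $y$. By (b), the first term of $I(g)$ is at most
\[
C\ell^d\sum_{r\text{ dyadic}}(m^2r^{-s}+r^{-d})\min\{1,r^2/\ell^2\}\lesssim m^2\ell^{d-s}+w_\ell .\qedhere
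\]
\end{proof}

\begin{lemma}[Correlated blocks]\label{lem:pair}
Let $\ell$ be large and $K$-regular, and write $f=f_\ell$. Let $h=f^2$; if $\varphi\ge0$, the choice $h=f$ is also allowed. Then there is $y$ with $2\ell<|y|_\infty\le(K+2)\ell$ such that $g=h(\cdot-y)$ satisfies $fg=0$ and
\[
\E[X(g)\cdot X(f^2)]\gtrsim_K\Sigma_\ell^2\asymp\sigma(g)\,\sigma(f^2).
\]
\end{lemma}

\begin{proof}
The supports are disjoint for every $y$ in the stated range. The expectation equals $\sum_{a,b\in B_\ell}f_a^2h_b\,G(y+b-a)$. For fixed $a$ and $b$, the point $y+b-a$ covers $B_{K\ell}\setminus B_{4\ell}$ as $y$ varies. Hence the sum of the expectations over $y$ is at least
\[
c\,\ell^{2d}(\chi_{K\ell}-\chi_{4\ell})\ge c\,\ell^{2d}\chi_\ell .
\]
There are $O_K(\ell^d)$ values of $y$, so one of them has the required property.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:key}
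Let $u$ be an equilibrium solution and write $f=f_\ell$. Let $g\ge0$ be nonzero and finitely supported, with $fg=0$. Suppose that, for some $\rho\in(0,1]$,
\[
\E[X(g)\cdot X(f^2)]\ge\rho\,\sigma(g)\,\sigma(f^2).
\]
Put
\[
\Omega=\frac{\gamma T\,\sigma(f^2)}{\sigma(f)^2},\qquad
\nu^2=\frac{I(f)}{\sigma(f)^2}+\frac{I(g)}{\sigma(g)^2}.
\]
Then there is $c_\rho>0$ such that the following hold.
\begin{enumerate}[(i)]
\item $\Omega\lesssim_\rho\nu$.
\item $1-\cC_\ell(t)\gtrsim_\rho(\Omega t)^2$ for $1\le t\le c_\rho\Omega/\nu^2$.
\item If $g$ is a translate of $f$ and $\nu^2\le c_\rho\Omega$, then $\Gamma_\ell\gtrsim_\rho\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\bar X=X(f)/\sigma(f)$, $\bar Y=X(g)/\sigma(g)$, $\bar P=P(f)/\sigma(f)$ and $\bar D=D(f)/\sigma(f)$.

\medskip\noindent\emph{Step 1: a Lipschitz observable correlated with the torque.}
Fix a smooth function $\theta\colon\R\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $M\ge1$ and $a,b\in\R^3$, let
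\[
\Phi(a,b)=\theta\Bigl(\frac{|a|^2+|b|^2}{M^2}\Bigr)\,b\times a,
\qquad U=\Phi(\bar X,\bar Y).
\]
Then $|\Phi|\le M^2$, $|\nabla\Phi|\le CM$ and $|\partial_a\Phi|\le C|b|$, with $C$ independent of $M$.

We have $R_f^iX(f)=e_i\times X(f^2)$, and $R_f^iX(g)=0$ because $fg=0$. Hence \eqref{eq:ward} gives
\[
\E[U\cdot\bar P]=\frac{T}{\sigma(f)^2}\,\E\sum_ie_i\cdot\partial_a\Phi(\bar X,\bar Y)\bigl[e_i\times X(f^2)\bigr].
\]
Note that $\sum_ie_i\cdot\bigl(b\times(e_i\times v)\bigr)=2\,b\cdot v$ for $b,v\in\R^3$. So the sum equals $2\bar Y\cdot X(f^2)$ outside the event $\mathcal B=\{|\bar X|^2+|\bar Y|^2>M^2\}$. On $\mathcal B$ it is bounded by $C|\bar Y||X(f^2)|$. Since $\mathbb P(\mathcal B)\le2/M^2$, H\"older's inequality and \eqref{eq:fourth} give
\[
\E\bigl[|\bar Y||X(f^2)|\mathbf 1_{\mathcal B}\bigr]\le C\sigma(f^2)/M .
\]
Thus $\gamma\E[U\cdot\bar P]\ge(2\rho-C/M)\,\Omega$. We fix $M$, depending only on $\rho$, such that
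\begin{equation}\label{eq:overlap}
\gamma\,\E[U\cdot\bar P]\ge\rho\,\Omega .
\end{equation}
Since $|U|\le M^2$ and $\|\bar P\|\lesssim\nu$, this proves (i).

\medskip\noindent\emph{Step 2: the swept area.}
Let
\[
\mathcal A(t)=\tfrac12\E\bigl[(U_0+U_t)\cdot(\bar X_t-\bar X_0)\bigr].
\]
We add the two identities in \eqref{eq:fb} and compare $U_0$ and $U_t$ with $U_r$. The terms $\E[U_r\cdot\bar D_r]$ cancel, and we obtain
\begin{align*}
\mathcal A(t)=\gamma t\,\E[U\cdot\bar P]
&+\frac12\int_0^t\E\bigl[(U_0-U_r)\cdot(\gamma\bar P_r+\bar D_r)\bigr]\,\rd r\\
&+\frac12\int_0^t\E\bigl[(U_t-U_r)\cdot(\gamma\bar P_r-\bar D_r)\bigr]\,\rd r .
\end{align*}
Let $t\ge1$. By \eqref{eq:second} and the Lipschitz bound for $\Phi$, both increments of $U$ have norm at most $C_\rho\nu t$. Also $\|\bar P\|+\|\bar D\|\lesssim\nu$. Together with \eqref{eq:overlap}, this gives $\mathcal A(t)\ge\rho\Omega t-C_\rho\nu^2t^2$. For a suitable $c_\rho$, therefore,
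\begin{equation}\label{eq:area-lower}
\mathcal A(t)\ge\tfrac12\rho\,\Omega t\qquad\text{for }1\le t\le c_\rho\Omega/\nu^2 .
\end{equation}
Now $\mathcal A(t)\le M^2\|\bar X_t-\bar X_0\|$ and $\|\bar X_t-\bar X_0\|^2=2(1-\cC_\ell(t))$. This proves (ii).

\medskip\noindent\emph{Step 3: the line width.}
If $g$ is a translate of $f$, then the processes $\bar X$ and $\bar Y$ have the same law. Hence $[\bar Y]^2=[\bar X]^2=2\Gamma_\ell$. Since $\Phi$ is Lipschitz,
\[
[U]\le CM\bigl([\bar X]+[\bar Y]\bigr)\lesssim_\rho\Gamma_\ell^{1/2}.
\]
By \eqref{eq:area-lower} with $t=1$ and Lemma~\ref{lem:area},
\[
\tfrac12\rho\,\Omega\le\mathcal A(1)\le C\,[U]\,[\bar X]\lesssim_\rho\Gamma_\ell .\qedhere
\]
\end{proof}

In the opposite direction, \eqref{eq:second} and \eqref{eq:Gamma} give, for $t\ge1$,
\begin{equation}\label{eq:upper}
1-\cC_\ell(t)\lesssim\min\Bigl\{1,\frac{t^2I(f_\ell)}{\sigma(f_\ell)^2}\Bigr\},
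\qquad
\Gamma_\ell\lesssim\frac{I(f_\ell)^{1/2}}{\sigma(f_\ell)} .
\end{equation}

\subsection{Proof of the results at the Curie point}\label{sec:proof-critical}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $m=0$ and $\chi=\infty$, Lemma~\ref{lem:blocks} gives, for large $\ell$,
\begin{equation}\label{eq:critical-statics}
\zeta_\ell\lesssim\chi_\ell\lesssim\ell^s,\qquad
\sigma(f_\ell)\asymp\sigma(f_\ell^2)\asymp\Sigma_\ell,\qquad
I(f_\ell)\lesssim w_\ell .
\end{equation}
Part (2) follows from \eqref{eq:upper}.

For (1), take the translate $g$ of $f_\ell$ provided by Lemma~\ref{lem:pair}. Proposition~\ref{prop:key} applies with $\rho\gtrsim_K1$, $\Omega\asymp\Sigma_\ell^{-1}$ and $\nu^2\lesssim w_\ell\Sigma_\ell^{-2}$. Since $\Sigma_\ell\gtrsim\ell^{d/2}$, we have $\nu^2/\Omega\lesssim w_\ell\ell^{-d/2}\to0$. Part (iii) of the proposition gives $\Gamma_\ell\gtrsim_K\Sigma_\ell^{-1}$. The bound $\Sigma_\ell\lesssim\ell^{(d+s)/2}$ is contained in \eqref{eq:critical-statics}.

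We turn to (3). If $s<1$, then $\chi_\ell\asymp\ell^s$, which gives the last assertion. In general, put $a_n=\log_2\chi_{2^{n+2}}$ and $b=2-\eta$. By \eqref{eq:critical-statics},
\begin{equation}\label{eq:eta}
\min\{s,1\}\le b\le s .
\end{equation}
Since $\chi_\ell$ is monotone, $b=\liminf a_n/n$. By Lemma~\ref{lem:blocks}(a), $0\le a_{n+1}-a_n\le C$.

Fix an integer $j>2/b$ and let $K=2^{j+2}$. Then $2^n$ is $K$-regular exactly when $a_{n+j}\ge a_n+1$. Let $\mathcal N$ be the set of such $n$. For large $N$,
\[
2N\le j(a_N-a_j)\le\sum_{n=1}^N(a_{n+j}-a_n)\le N+Cj\,|\mathcal N\cap[1,N]| .
\]
So $\mathcal N$ has positive lower density.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HH}]
The bounds on $\eta$ are \eqref{eq:eta}. The lower bounds on $z$ follow from Theorem~\ref{thm:main}(2). By Theorem~\ref{thm:main}(1), the upper bounds follow once we show that $\liminf_{n\in\mathcal N}a_n/n=b$, in the notation of the last proof.

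Given $\varepsilon>0$, choose an arbitrarily large $n$ with $a_n\le(b+\varepsilon)n$. The progression $n,n+j,n+2j,\dots$ meets $\mathcal N$, since otherwise $b\le1/j$. Let $n'$ be its first element in $\mathcal N$. Then
\[
a_{n'}\le a_n+(n'-n)/j\le(b+\varepsilon)n'.\qedhere
\]
\end{proof}

\subsection{Proof of the results on conductivity and response}\label{sec:proof-NN}

\begin{proof}[Proof of Theorem~\ref{thm:NN}]
The static estimates do not involve $\gamma$. They give $\ell^2\lesssim\Sigma_\ell\lesssim\ell^{5/2}$ and $0\le\eta\le1$.

(1) For $\gamma=0$ the dynamics on a torus is reversible. The Dirichlet form of each component of $X(f)$ equals $\lambda_eT|\nabla f|_2^2$. The spectral theorem and the inequality $1-e^{-v}\le v$ give
\[
\|X_t(f)-X_0(f)\|^2\le6\lambda_eTt\,|\nabla f|_2^2 ,
\]
and this passes to the limit. Hence $\Lambda\le\lambda_e$ and $1-\cC_\ell(t)\lesssim\min\{1,t/(\ell^2\chi_\ell)\}$. Integration yields $\Gamma_\ell\lesssim(\log\ell)/(\ell^2\chi_\ell)$, so $z\ge4-\eta$.

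(2) Corollary~\ref{cor:HH} gives $z\le5/2$. Let $\delta>0$. By \eqref{eq:upper} and \eqref{eq:critical-statics}, the times outside $[\delta\Sigma_\ell/\ell,\Sigma_\ell/\delta]$ contribute at most $C\delta/\Sigma_\ell$ to $\Gamma_\ell$. If $\delta=\delta(K)$ is small, Theorem~\ref{thm:main}(1) therefore gives
\[
\int_{\delta\Sigma_\ell/\ell}^{\Sigma_\ell/\delta}\frac{1-\cC_\ell(t)}{t}\,\frac{\rd t}t\gtrsim_K\frac1{\Sigma_\ell}.
\]
So some $t$ in this interval satisfies $(1-\cC_\ell(t))/t\gtrsim_K1/(\Sigma_\ell\log\ell)$. The claim follows, because $\sigma(f_\ell)\asymp\Sigma_\ell$ and $|\nabla f_\ell|_2^2\lesssim\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
Write $f=f_\ell$, and take $y$ and $g$ from Lemma~\ref{lem:pair} with $h=f$. The computation in Step~1 of the proof of Proposition~\ref{prop:key}, without the cutoff, gives
\[
\mathcal R(0)=2T\,\E[X(g)\cdot X(f^2)]\gtrsim_K\Sigma_\ell^2 .
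\]
By the second identity in \eqref{eq:fb} and stationarity,
\[
\gamma\int_0^t\mathcal R(r)\,\rd r=\E\bigl[F_t\cdot(X_t(f)-X_0(f))\bigr]+\int_0^t\E[F_r\cdot D_0(f)]\,\rd r .
\]
We have $\|F\|\lesssim\Sigma_\ell^2$ by \eqref{eq:fourth}, and $\|D(f)\|\lesssim|\Delta f|_2\lesssim\ell^{d/2-2}\le\ell^{-1/2}$. Hence the right side is $O(\Sigma_\ell^3+t\ell^{-1/2}\Sigma_\ell^2)$.
\end{proof}

\subsection{Proof of the sharp bounds}\label{sec:proof-sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Write $f=f_\ell$. In case (2), all constants may depend on $m$.

\medskip\noindent\emph{Step 1: static estimates.}
Lemma~\ref{lem:blocks}(b) gives $\chi_\ell\asymp m^2\ell^d+\ell^s$. In case (1) this holds for $\ell\le\xi$, because $s<1$. In case (2) we have $\xi=\infty$, and it holds for all $\ell$, because $s<d$. Consequently there is $K$ such that every $\ell\le\xi/K$ is $K$-regular. For these scales,
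\[
\Sigma_\ell\asymp\ell^{d+s}\omega_\ell .
\]
In case (1) we have $w_\ell=1$, and in case (2) we have $w_\ell\lesssim\ell^{d-s}$. In both cases, Lemma~\ref{lem:blocks}(c) gives
\[
I(f)+I(f^2)\lesssim m^2\ell^{d-s}+1\asymp\ell^{d+s}\omega_\ell^2 .
\]
Finally $m\sum_xf_x=0$, so \eqref{eq:IR2} gives $\sigma(f)^2\lesssim\ell^{d+s}$.

\medskip\noindent\emph{Step 2: comparison of the two frequencies.}
Apply Proposition~\ref{prop:key} with the translate $g$ of $f^2$ given by Lemma~\ref{lem:pair}. Since $\sigma(f)\lesssim\Sigma_\ell\asymp\sigma(g)$, Step~1 yields
\[
\Omega\asymp\frac{\ell^{d+s}}{\sigma(f)^2}\,\omega_\ell,
\qquad
\nu^2\lesssim\frac{\ell^{d+s}}{\sigma(f)^2}\,\omega_\ell^2 .
\]
Part (i) of the proposition now forces $\sigma(f)^2\gtrsim\ell^{d+s}$. Therefore $\sigma(f)^2\asymp\ell^{d+s}$ and $\Omega\asymp\nu\asymp\omega_\ell$.

The lower bound on $1-\cC_\ell(t)$ is part (ii) of the proposition. Integrating it over $1\le t\le c/\omega_\ell$ gives $\Gamma_\ell\gtrsim\omega_\ell$ for large $\ell$. The upper bounds follow from \eqref{eq:upper}.
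\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
We have $\Sigma_\ell\asymp\ell^z$ and $I(f_\ell)\lesssim1$. Applying \eqref{eq:fourth} to the positive and negative parts of $f_\ell$ gives $\E|Z^\ell_t|^4\lesssim1$. By \eqref{eq:ito},
\[
Z_t^\ell=Z_0^\ell+\int_0^t\bigl(\gamma P_{\ell^zr}(f_\ell)+D_{\ell^zr}(f_\ell)\bigr)\,\rd r+\ell^{-z}N_{\ell^zt}.
\]
The integrand is bounded in $L^2(\mathbb P)$ by \eqref{eq:second}. The last term is a Brownian motion with variance $O(\ell^{-1-z}t)$. This gives tightness, and shows that every limit has paths in $H^1_{\rm loc}$. By the fourth moment bound, \eqref{eq:sharp} passes to the limit.
\end{proof}

\end{document}
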